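# A group is good if and only if it is amenable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Topological surgery in dimension four and the five-dimensional s-cobordism theorem hold when the fundamental group is *good* in the sense of Freedman and Quinn. We determine the class of good groups: it is exactly the class of amenable groups.

## 1. Introduction

Let $M$ be the four-dimensional thickening of a disc-like capped grope of height $1.5$, in which caps may meet caps. A group $\pi$ is **good** if, for every such $M$ and every homomorphism $\phi:\pi_1M\to\pi$, the framed attaching circle bounds an immersed disc in $M$ whose double point loops lie in $\ker\phi$ ([FT], [BKKPR], [PRT, Definition 3.2]).

**Previous results.** Freedman proved the disc embedding theorem for the trivial group and then for elementary amenable groups [F1, F2]. Freedman–Teichner [FT] and Krushkal–Quinn [KQ] proved that groups of subexponential growth are good. Hence so are all groups in the class $\mathcal{SG}$ they generate under subgroups, quotients, extensions and direct limits. Krushkal [K2] recently proved that groups of finite collision rank are good. This gives good amenable groups outside $\mathcal{SG}$, and he asked for finitely presented examples.

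In the other direction, two recent OpenAI preprints disprove the unrestricted disc embedding conjecture, so groups containing $F_2$ are not good [O1, O2]. Special surgery problems over such groups were solved by Krushkal–Lee [KL] and Hegenbarth–Repovš [HR].

**Theorem 1.1.** *A group is good if and only if it is amenable.*

Both implications are new. Together with [FQ, Theorems 5.1A, 7.1A, 11.3A] and [PRT, Theorem A], the theorem gives the following.

**Corollary 1.2.** *For every amenable fundamental group, the topological disc embedding theorem and the five-dimensional s-cobordism theorem hold, and the four-dimensional topological surgery sequence is exact.*

For example, the finitely presented amenable group outside $\mathcal{SG}$ in [BV] is good. Free Burnside groups of rank at least two and large odd exponent [Ad] and the Lodha–Moore group [LM] are not good, although they do not contain $F_2$. We do not claim that the surgery sequence fails for each nonamenable group.

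**Method and credit.** Sections 2 and 3 show that amenable groups are good. We iterate the grope splitting of [K1, KQ] and pass to the limit, a profinite cubic graph with labels in $\pi$. Paths with trivial label can be resolved geometrically, as in [KQ]. The new point is that, where no such paths exist, one Følner set selects pairwise disjoint caps.

Sections 4–6 prove the converse. Using random labellings in the spirit of Gromov [Gr], we show that a good nonamenable group would solve a disc problem on dense graphs of large girth. Theorem 4.1 excludes this.

The method behind Theorem 4.1 is that of [O1, O2]. The plumbings with extra handles, the Chern–Simons potentials and their ideal identities, algebraization, and the pairing in characteristic $p$ all come from there. Those papers treat a one-vertex graph and its double cover. We need an inequality for arbitrary bipartite graphs, allowing singular discs and a nontrivial local system on the walls. We give a full proof, which uses no result of [O1, O2].

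## 2. Profinite cubic graphs

A *labelled cubic graph* consists of:

- a profinite set $X$ of vertices;
- a continuous free involution $h\mapsto\bar h$ on the set $X\times\{1,2,3\}$ of *half-edges*;
- a locally constant label $\ell(h)\in\pi$ with $\ell(\bar h)=\ell(h)^{-1}$.

The half-edge $h=(x,i)$ starts at $x$, has *index* $i$, and ends where its *opposite* $\bar h$ starts.

A *path* is a sequence $h_1,\dots,h_k$, $k\ge1$, of consecutive half-edges with $h_{j+1}\ne\bar h_j$. It is *null* if $\ell(h_1)\cdots\ell(h_k)=1$, and *simple* if its $k+1$ vertices are distinct.

Let the initial vertex of a path vary over a small clopen set $U_0$, and follow the same indices. We obtain a family of paths on which the labels and the indices of all $h_j,\bar h_j$ are constant. Their $j$-th vertices form a clopen set $U_j$ homeomorphic to $U_0$. Such a family is a *strip* if its paths are null and $U_0,\dots,U_k$ are disjoint. Every simple null path belongs to a strip.

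A *choice* on a set of vertices continuously assigns to each vertex a half-edge starting there, with no two assigned half-edges opposite. A clopen set $A$ is *solvable* if it is the disjoint union of finitely many strips and a set carrying a choice whose half-edges end in $A$.

**Proposition 2.1.** *If $\pi$ is amenable, then $X$ is solvable.*

*Proof.* **Step 1: unions.** We start with an observation.

(a) If $A$ is solvable and a clopen set $A'$ carries a choice ending in $A\cup A'$, then $A\cup A'$ is solvable.

Indeed, use the new choice only on $A'\setminus A$. There is no conflict, because the old half-edges start and end in $A$.

The union of a solvable set $A$ and a strip is also solvable. The paths of the strip that miss $A$ form a strip disjoint from $A$. On each other path, direct the vertices outside $A$ towards the first vertex of that path in $A$, and apply (a). Adding strips one at a time and then using (a), we see that a union of two solvable sets is solvable.

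Let $O$ be the union of all solvable sets, and put $Y=X\setminus O$. Every compact subset of $O$ lies in a solvable set, so it suffices to prove $Y=\emptyset$. No edge joins $Y$ to $O$: otherwise (a) would apply to a small neighbourhood of its end in $Y$. We also have:

(b) If a relatively clopen set $Z\subset Y$ carries a choice ending in $Z$, then $Z=\emptyset$.

To prove this, extend the assigned indices continuously to a clopen set $A'$ with $A'\cap Y=Z$. Delete from $A'$ the vertices whose half-edge is opposite to another assigned one. They form a clopen set missing $Z$. The endpoints outside $A'$ of the remaining assigned half-edges form a compact subset of $O$. By (a), $A'\subset O$, so $Z$ is empty.

**Step 2: $Y$ contains no null path.** Suppose it does. Among the null paths in $Y$ of some fixed length, take one with the most distinct vertices, and call its vertices $x_0,\dots,x_k$. It is not simple, since strips lie in $O$. Choose $i<j$ with $x_i=x_j$ and $j-i$ minimal.

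Move the initial vertex in a small relatively clopen subset of $Y$. The path stays null and stays in $Y$, and distinct vertices stay distinct. By maximality, equal vertices stay equal. So the vertices in positions $i,\dots,j-1$ fill out disjoint relatively clopen sets, whose union $Z$ is a union of disjoint cycles.

Assign the forward half-edges of these cycles. The only possible opposite pair is $h_{i+1}=\bar h_j$. Freeness of the involution excludes this if $j-i=1$, the definition of a path excludes it if $j-i=2$, and minimality excludes it otherwise. This contradicts (b).

**Step 3: the Følner set.** Let $S$ be the finite set of labels. By amenability there is a finite set $F\subset\pi$ such that $F^\circ=\{g\in F:gS\subset F\}$ satisfies $|F^\circ|>|F|/2$. Order $F$ linearly.

Form a graph on $Y\times F$. It has a half-edge $(h,g)$, with opposite $(\bar h,g\ell(h))$, whenever $g$ and $g\ell(h)$ lie in $F$. By Step 2, no path in this graph repeats an $F$-coordinate. Thus each component is a tree with at most $|F|$ vertices. Root it at its vertex of least $F$-coordinate.

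Set $\tau(h,g)=1$ if $(h,g)$ points away from the root, $-1$ if it points towards the root, and $0$ if it is absent. Since components have bounded size,
$$\Theta(h)=\sum_{g\in F}\tau(h,g)$$
is locally constant. Also $\Theta(\bar h)=-\Theta(h)$.

At most one half-edge at $(y,g)$ points towards the root. So the sum of $\tau$ at this vertex is at least $1$ if $g\in F^\circ$, and at least $-1$ otherwise. Hence
$$\sum_{i=1}^3\Theta(y,i)\ \ge\ 2|F^\circ|-|F|\ >\ 0 .$$
Assign to each $y$ its first half-edge with $\Theta>0$. This is a choice on $Y$, so $Y=\emptyset$ by (b). ∎

## 3. Amenable groups are good

Let $M$ and $\phi$ be as in the definition, with $\pi$ amenable, and let $\widetilde M\to M$ be the associated principal $\pi$-cover.

It suffices to find a null-homotopy of the attaching circle over whose image this cover has a section. The lifted disc is then disjoint from its nontrivial translates. This persists when we perturb it to a generic immersion, whose double point loops therefore lie in $\ker\phi$. As $M$ has the homotopy type of a graph, the disc is homotopic rel boundary to the framed disc obtained by contracting the grope. Its relative Euler number is thus even, and local cusps correct the framing.

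### 3.1 Splitting

Fix a lift to $\widetilde M$ of the abstract capped grope, which is simply connected. A *flag* $h$ is a double point with an ordering of its two sheets; it *lies on* the cap containing the first sheet. Reversing the order gives $\bar h$. The label $\ell(h)$ is defined by requiring that the lift of the first sheet meet $\ell(h)$ times the lift of the second.

We use grope splitting ([K1, Lemma 4], [KQ, §2]). The basic move divides a cap or an upper surface along an arc, tubes the stage below along that arc, and doubles the dual subgrope. It is performed in the thickening before plumbing. All new double points are therefore parallel copies of old ones and have the same labels. Iterating the move gives the following.

1. We may assume that all upper surfaces have genus one. The grope then consists of a planar surface $\Pi$ and finitely many *branches*. A branch $b$ has a base punctured torus with boundary $\gamma_b\subset\partial\Pi$. This torus carries cap 1 and a second punctured torus, which carries caps 2 and 3.
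2. If the three caps of a branch are divided into pieces, the branch can be replaced by one branch for each triple of pieces. The new caps are parallel copies of those pieces.

Arrange (1), and add trivial self-intersections so that every cap carries a flag. Apply (2) to all branches simultaneously, with one flag in each piece, and repeat. Let $B_n$ and $H_n$ be the sets of branches and flags after $n$ rounds. Then
$$B_{n+1}=\{\beta=(b;h_1,h_2,h_3): b\in B_n,\ h_i\in H_n\text{ lies on cap } i\text{ of }b\},$$
$$H_{n+1}=\{((\beta,i),(\beta',j)): h_j(\beta')=\overline{h_i(\beta)}\}.$$

The maps $\beta\mapsto b$ and $((\beta,i),(\beta',j))\mapsto h_i(\beta)$ are surjective and respect opposites and labels. Every cap carries a flag, and all flags on one cap at level $n+1$ have the same image in $H_n$. So, with $X=\varprojlim B_n$, we have $\varprojlim H_n=X\times\{1,2,3\}$. This is a labelled cubic graph.

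Apply Proposition 2.1. The finitely many clopen sets involved are defined at some level $n$, and we work with the grope at that level. Each branch now either has one chosen cap, or has a position $j\in\{0,\dots,k\}$ in a strip with labels $g_1,\dots,g_k$. In the second case it has a *forward* cap if $j<k$ and a *backward* cap if $j>0$. Discard all other caps, and let $K_b$ be what remains of the branch $b$.

Every flag lifts to the inverse limit. Consequently:

(∗) Each remaining double point joins a forward cap in position $j-1$ of a strip to a backward cap in position $j$ of the same strip, and has label $g_j$.

In particular each $K_b$ is embedded. The curve $\gamma_b$ is an iterated commutator of the three cap curves, so any one cap makes it null-homotopic.

### 3.2 Resolving a strip

If a branch retains cap 1 and one other cap, compress its upper torus along that other cap. This turns the upper torus into a cap and preserves (∗). So in every branch of position $0<j<k$, the backward cap $c'$ and the forward cap $c''$ are attached to dual curves on one torus. For $j>0$, let $K_b^-$ be $K_b$ without its forward cap.

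For $0<j<k$, a meridian of $c'$ is null-homotopic near $K_b$ in the complement of $K_b^-\cup\Pi$. To see this, restrict the normal circle bundle of the surface to $\partial c''$. The resulting torus meets $K_b^-$ in one point, on $c'$. So the meridian is a commutator of a fibre and a longitude, and the longitude bounds a disc in $c''$.

Fix a strip. On each $K_b$ in position $j$, take $g_1\cdots g_j$ times the chosen lift. By (∗), this defines a section over the union of these complexes, and hence over a neighbourhood $N$ of it. Since $g_1\cdots g_k=1$, this section agrees with the chosen lift in positions $0$ and $k$. Take $N$ disjoint from all other branches and from the neighbourhoods of the other strips.

For each $b$ in position $0$, choose a null-homotopy of $\gamma_b$ in $K_b$. Call this family of singular discs $\mathcal A$. For $j=1,\dots,k-1$ in turn, make $\mathcal A$ transverse to the backward caps in position $j$. Then replace a small disc around each intersection point by one of the null-homotopies just described.

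By (∗), after step $j$ the family $\mathcal A$ misses $K_b^-$ in positions $1,\dots,j$. In later positions it meets only the backward caps of position $j+1$. It remains inside $N$.

Do this for every strip. Let $L$ be the union of $\Pi$, all the $K_b^-$, and the complexes $K_b$ outside the strips. By (∗), $L$ is embedded, so the chosen lift is a section over $L$. The families $\mathcal A$ meet $L$ only along the curves $\gamma_b$ in position $0$ and in the complexes in position $k$. The sections agree at those points.

Thus the cover has a section over the union of $L$ and the families $\mathcal A$. Every $\gamma_b$, and hence the attaching circle, is null-homotopic in this union. Therefore $\pi$ is good. ∎

## 4. Good groups are amenable

### 4.1 Plumbings and cuts

A *block* $B$ is built from an oriented four-dimensional 1-handlebody $B^0$. Its 1-handles are $h_1,\dots,h_n$ and $z_s$, where $s$ runs over a finite set of *ports*. We attach a standard cancelling 2-handle $D^2\times D^2$ to each $z_s$. The *patch* of $s$ is the neighbourhood $\frac12D^2\times D^2$ of the cocore.

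The part $K$ of $\partial B$ outside the patches is the exterior of an unlink in $\#^nS^1\times S^2$. The group $\pi_1K=\pi_1B^0$ is free on the $h_i$ and the meridians $z_s$. The longitudes are trivial in it.

Given a graph $\Gamma$, take a block $B_v$ with $n\ge9$ for each vertex, with the half-edges at $v$ as ports. The number $n$ may depend on $v$. For each edge, identify its two patches by exchanging the factors. This gives an oriented 4-manifold $M$, a *plumbing along* $\Gamma$. It is homotopy equivalent to $\Gamma$ with the circles $h_i$ attached at each vertex. Its boundary consists of the $K_v$, glued along tori $T_e$ by exchanging meridians and longitudes.

Take a branch as in §3.1 and replace each of its three caps by a capped punctured torus. The thickening $N$ of this capped grope is a block with six ports and $n=0$. Its attaching circle represents a word $w(z_1,\dots,z_6)$ with
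$$w\equiv\big[[z_1,z_2],[[z_3,z_4],[z_5,z_6]]\big]^{\pm1}$$
modulo the seventh term of the lower central series. The *test loops* of a block are the classes
$$w\big(h_{i_1}z_{s_1}h_{i_1}^{-1},\dots,h_{i_6}z_{s_6}h_{i_6}^{-1}\big)\in\pi_1K,$$
for all ports $s_1,\dots,s_6$ and all $i_1,\dots,i_6\le9$, with repetitions allowed.

A *cut* of $M$ is a family of disjoint, connected, oriented, proper smooth 3-submanifolds $Y_e$, with $\partial Y_e=T_e$, that divide $M$ into connected pieces $V_v$ with $\partial V_v=K_v\cup\bigcup_{e\ni v}Y_e$.

**Theorem 4.1.** *Let $M$ be a plumbing along a finite connected bipartite graph with vertex set $\mathcal V$ and edge set $\mathcal E$. Suppose $M$ has a cut in which, for every $v$, all test loops of $B_v$ are null-homotopic in $V_v$. Then $|\mathcal E|\le10|\mathcal V|$.*

This is proved in §§5–6. The next lemma produces cuts. Let $\Gamma$ be as in the theorem, let $\widetilde\Gamma$ be its universal cover, and let $\widetilde M$ be the corresponding cover of $M$.

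**Lemma 4.2.** *Suppose there is an equivariant family of disjoint compact sets $S_x\subset\widetilde M$, indexed by the vertices of $\widetilde\Gamma$. Suppose $S_x\cap\partial\widetilde M\subset\operatorname{int}K_x$, and $S_x$ contains null-homotopies of representatives in $K_x$ of all test loops. Then $M$ has a cut as in Theorem 4.1.*

*Proof.* Map $\partial\widetilde M$ equivariantly to $\widetilde\Gamma$, sending thin collars of the tori across the edges and the rest of $K_x$ to $x$. Send $S_x$ to $x$ also. A tree is an absolute retract, so this map extends equivariantly over $\widetilde M$. Make the induced map $f:M\to\Gamma$ transverse to the edge midpoints. Let $Y_e$ be the component containing $T_e$ of the preimage of the midpoint of $e$.

The other components are closed, and $H_3(M)=0$. So the intersection numbers of any loop with the $Y_e$ are the coefficients of its image in $H_1(\Gamma)$. A path in $\partial M$ from $K_v$ to a different $K_{v'}$ gives a 1-chain that is not a cycle. Hence no path from $K_v$ to $K_{v'}$ avoids all the $Y_e$. Every complementary piece contains some $K_v$, so the $Y_e$ form a cut. The given null-homotopies miss it. ∎

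### 4.2 Deduction of the converse

Suppose $\pi$ is good and nonamenable. By Kesten's theorem [Ke], after taking a convolution power, there is a finite family $(g_s)_{s\in S}$ in $\pi$ whose uniform distribution $\mu$ is symmetric and has convolution norm at most $1/48$ on $\ell^2(\pi)$. In particular $\mu^{*k}(1)\le48^{-k}$.

Let $M_0$ be the plumbing, with $n=9$, along the rose with petals $S\times\{1,\dots,24\}$. Let $\mathbb F$ be the fundamental group of the rose, and define $\phi:\mathbb F\to\pi$ by $\phi(s,i)=g_s$.

**Step 1: one application of goodness.** For each test loop, embed a copy of $N$ in the block. Embed its six 2-handles as thin parallel handles $D^2\times(\text{small disc})$ inside the 2-handles $s_1,\dots,s_6$. The rest of $N$ consists of collars of six attaching solid tori, joined by tubes to a ball. Embed it in $B^0$, routing the tubes to realize the conjugators $h_{i_1},\dots,h_{i_6}$.

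By general position these copies can be taken disjoint. For the same reason, each attaching circle is homotopic to its test loop in $K$ through a singular annulus in $B^0$ that avoids the interiors of all the copies.

After plumbing, we have capped gropes in $M_0$ with only cap–cap intersections. Contract their top tori one at a time, each time pushing all other caps off the contraction [FQ, §2.3]. The result is a family of pairwise disjoint capped gropes of height $1.5$.

Since $\pi$ is good, each contains a disc whose double point loops die under $\pi_1M_0\to\mathbb F\to\pi$. Take the interiors of these discs in the interiors of the thickenings, and adjoin the annuli.

Lift these null-homotopies to the $\mathbb F$-cover $\widetilde M_0$, starting in the identity block, and let $S_1$ be the union of their images. By construction and compactness, there is $R$ such that for all $g\in\mathbb F$,
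$$gS_1\cap S_1\ne\emptyset\quad\Longrightarrow\quad\phi(g)=1\ \text{ and }\ |g|\le R. \tag{4.1}$$

**Step 2: a dense graph without short null paths.** Free groups are residually finite. So the graph with two vertices joined by 24 edges has a finite cover of girth greater than $R$. Say it has $m$ vertices, and hence $12m$ edges.

Orient all edges from one vertex class to the other. Map each edge lying over edge $i$ to a petal $(s,i)$, choosing the elements $s$ independently and uniformly. This is an immersion into the rose.

A non-backtracking path of length $k\le R$ has distinct edges, so its label in $\pi$ is trivial with probability at most $48^{-k}$. The expected number of such null paths is at most $m\sum_{k=1}^R24^k48^{-k}<m$. Fix a labelling with fewer than $m$ of them, and delete one edge from each. More than $11m$ edges remain. Some component $\Gamma$ therefore has $|\mathcal E|>10|\mathcal V|$ and no null path of length at most $R$.

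**Step 3: a cut.** The immersion identifies $\widetilde\Gamma$ with a subtree of the Cayley tree of $\mathbb F$. By (4.1), the sets $S_x=xS_1$, for $x$ a vertex of $\widetilde\Gamma$, are disjoint.

The quotient $\widetilde M_0/\pi_1\Gamma$ is a plumbing along $\Gamma$ with trees attached. Truncate the trees far enough out to contain the images of the $S_x$.

A block with one port is the union of its patch, an external collar on a solid torus, and 1-handles. So plumbing on a leaf block only adds 1-handles near the port concerned. Absorbing leaves repeatedly shows that the truncated manifold is a plumbing along $\Gamma$, with extra handles $h_i$. Its test loops are among those already treated.

Lemma 4.2 now gives a cut that contradicts Theorem 4.1. It remains to prove that theorem.

## 5. An algebraic inequality

Write $\mathbb C\langle x\rangle$ for the ring of algebraic power series in a tuple $x$.

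Let $\mathcal E'\subset\mathcal E$ be finite sets, and let $y=(y_e)_{e\in\mathcal E}$ consist of disjoint tuples of variables. Let $P_e\in\mathbb C\langle y_e\rangle$ have order at least 3. For $e\in\mathcal E'$, let $q_e\in\mathbb C\langle y_e\rangle$ have order at least 2. Put
$$T=\mathbb C[t_e:e\in\mathcal E']/(t_e^2),\qquad\Phi_-=\sum_{\mathcal E}P_e,\qquad\Phi_+=\Phi_-+\sum_{\mathcal E'}t_eq_e .$$
Let $y^+$ and $y^-$ be substitutions for $y$ with entries in the maximal ideals of $T\otimes\mathbb C\langle x^+\rangle$ and $\mathbb C\langle x^-\rangle$ respectively. Let $\mathfrak j_\pm$ be the ideal generated by the entries of $(\nabla_y\Phi_\pm)(y^\pm)$. For $I\subset\mathcal E'$, write $t_I$ and $q_I$ for the products over $I$.

**Proposition 5.1.** *Suppose that:*

1. *the matrix $(\partial y^+/\partial x^+,\ \partial y^-/\partial x^-)$ is invertible at the origin;*
2. $\Phi_\pm(y^\pm)\in\mathfrak j_\pm^2$;
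3. *$t_I\in\mathfrak j_+$ whenever $|I|>N_+$, and $q_I(y^-)\in\mathfrak j_-$ whenever $|I|>N_-$.*

*Then $|\mathcal E'|\le N_++N_-$.*

*Proof.* **Step 1: positive characteristic.** The data and the witnesses for the ideal memberships involve finitely many algebraic power series. Their coefficients lie in a finitely generated subring of $\mathbb C$. This is Eisenstein's theorem, which follows by defining an étale neighbourhood of the origin over such a ring. Adjoin the inverse of the determinant in (1) and reduce modulo a maximal ideal. We now have the same hypotheses for formal power series over a field $k$ of characteristic $p>0$.

**Step 2: exact vanishing.** Fix a sign and drop it from $\Phi$. Put $\nu=\nabla\Phi(y^\pm)$ and write $\Phi(y^\pm)=\nu^{\mathsf T}S\nu$ for a matrix $S$. Taylor expansion gives
$$\Phi(y^\pm+\Delta)=\Phi(y^\pm)+\nu^{\mathsf T}\Delta+\Delta^{\mathsf T}C(\Delta)\Delta .$$
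Since $\Phi$ has order at least 3 in $(t,y)$, the matrix $C$ has no constant term. So the equation $L=-S-L^{\mathsf T}C(L\nu)L$ can be solved by iteration.

Replace $y^\pm$ by $y^\pm+L\nu$. Now $\Phi(y^\pm)=0$. The linear part is unchanged, because $\nu$ has order at least 2. The new gradient is an invertible matrix times $\nu$, so $\mathfrak j_\pm$ and (3) are unchanged too.

By (1), both substitution homomorphisms are surjective. Their kernels have generators $f_i\in T[[y]]$ and $f'_j\in k[[y]]$ such that $(f|_{t=0},f')$ is a coordinate system. Thus
$$\Phi_+\in(f),\qquad\Phi_-\in(f'),\qquad t_I\in(f,\nabla\Phi_+),\qquad q_J\in(f',\nabla\Phi_-)$$
for $|I|>N_+$ and $|J|>N_-$.

**Step 3: two classes.** Let $\Omega=\bigotimes_e\Omega_e$ be the de Rham algebra of $k[y]$ modulo the $p$-th powers of the variables. Extend $d$ linearly over $T$. Let $\int$ extract the coefficient of $\prod y_i^{p-1}dy_i$; it vanishes on $d$-exact forms. Put
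$$c_+=\prod_if_i^{p-1}df_i,\qquad c_-=\prod_j(f'_j)^{p-1}df'_j .$$
These forms are $d$-closed. Since $f_i^p=0$, both $f_i$ and $df_i$ annihilate $c_+$, and similarly for $c_-$. Hence $d\Phi_\pm\wedge c_\pm=0$. Also $\int c_+|_{t=0}\wedge c_-\ne0$, because in any coordinate system this product spans the socle of the top forms.

Contraction with $\partial/\partial y_i$ shows that $\partial\Phi_\pm/\partial y_i$ acts as zero on the cohomology of the differential $d\Phi_\pm\wedge$. In these cohomologies, therefore,
$$t_I[c_+]=0\quad(|I|>N_+),\qquad q_J[c_-]=0\quad(|J|>N_-). \tag{5.1}$$

Let $H_e=H(\Omega_e,dP_e\wedge)$, so that $H=\bigotimes H_e$ is the cohomology of $d\Phi_-\wedge$. The operator $d$ induces differentials $\delta_e$ on $H_e$, and their tensor differential $\delta$ on $H$. The functional $\chi(\omega)=\int c_+|_{t=0}\wedge\omega$ is defined on $H$. It vanishes on $\operatorname{im}\delta$, and it is nonzero on the $\delta$-cycle $[c_-]$.

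**Step 4: a pure tensor.** Choose a homogeneous basis of each $H_e$ containing bases of $\ker\delta_e$ and, for $e\in\mathcal E'$, of $\ker q_e$. Expand $[c_-]$ in the tensor basis. By (5.1), in each term at most $N_-$ of the factors indexed by $\mathcal E'$ lie outside $\ker q_e$.

Let $c'$ be the sum of those terms whose factors all lie in $\ker\delta_e$. Coordinate projection onto $\ker\delta_e$, followed by passage to $\delta_e$-cohomology, is a quasi-isomorphism. The tensor product of these maps takes the same value on the cycles $[c_-]$ and $c'$. So their difference is $\delta$-exact, and $\chi(c')\ne0$.

Suppose $|\mathcal E'|>N_++N_-$. Then there are a tensor $\bigotimes[\omega_e]$ on which $\chi$ is nonzero and a set $I\subset\mathcal E'$, $|I|>N_+$, such that $q_e[\omega_e]=\delta_e[\omega_e]=0$ for $e\in I$. For these $e$, write
$$q_e\omega_e=dP_e\wedge\alpha_e,\qquad d\omega_e=dP_e\wedge\beta_e .$$
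Differentiating the first equation gives $dq_e\wedge\omega_e=-dP_e\wedge(d\alpha_e+q_e\beta_e)$. Thus $\omega_e+t_e(d\alpha_e+q_e\beta_e)$ is a cycle for $(dP_e+t_e\,dq_e)\wedge$.

Set $t_e=0$ for $e\notin I$. The product $\omega$ of these lifts and the remaining $\omega_e$ is a cycle for $d\Phi_+\wedge$. The element $\int c_+\wedge\omega$ has nonzero constant term, so it is a unit in $k[t_e:e\in I]/(t_e^2)$. By (5.1), the nonzero element $t_I$ annihilates it. This is a contradiction. ∎

## 6. Proof of Theorem 4.1

### 6.1 Tangent spaces

Let $G=SL_2(\mathbb C)$, with Lie algebra $\mathfrak g$ and the trace pairing. Write $\mathcal V=\mathcal V_+\sqcup\mathcal V_-$, and orient $Y_e$ as part of the boundary of its plus piece. On $T_e$ choose positively oriented coordinates $(\theta,\psi)\in(\mathbb R/\mathbb Z)^2$. Choose them so that the $\theta$-circle is the meridian on the plus side and the $\psi$-circle is the meridian on the minus side.

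Choose base points $*_e\in T_e$. Let $W_v\subset K_v$ be a rose representing the $h_i$, together with the arcs to the points $*_e$ that base the meridians. The inclusion of $W=\bigcup W_v$ in $M$ is a homotopy equivalence.

The adjoint representation is irreducible, so $\operatorname{Ad}G$ spans $\operatorname{End}\mathfrak g$. Take a flat $G$-bundle $\rho$ on $M$ such that $\operatorname{Ad}\rho(h_1),\dots,\operatorname{Ad}\rho(h_9)$ is a basis of $\operatorname{End}\mathfrak g$ at each vertex, with trivial transport along the arcs. It is trivial on each $T_e$. All cohomology in this section has coefficients in $\operatorname{ad}\rho$, unless stated otherwise.

Put $\mathcal T_v=H^1(V_v,W_v)$ and $\mathcal T_e=H^1(Y_e,*_e)$. Since $H^*(M,W)=0$ and $H^2(M)=0$, Mayer–Vietoris gives
$$\bigoplus_v\mathcal T_v\xrightarrow{\ \cong\ }\bigoplus_e\mathcal T_e,\qquad H^2(V_v)\hookrightarrow\bigoplus_{e\ni v}H^2(Y_e). \tag{6.1}$$

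Restriction to the torus is a map $(a,b):\mathcal T_e\to\mathfrak g\oplus\mathfrak g$ with kernel $H^1(Y_e,T_e)$. Its image is Lagrangian, by Poincaré–Lefschetz duality. Longitudes die in $K_v$, so classes from the plus side have $b=0$ and classes from the minus side have $a=0$. By (6.1), the image is therefore $\lambda_e\oplus\lambda_e^\perp$ for a subspace $\lambda_e\subset\mathfrak g$. Put $r_e=\dim\lambda_e$.

After exchanging plus and minus if necessary, the set $\mathcal E'=\{e:r_e\ge1\}$ contains at least half of the edges.

For each edge choose dual bases of $\mathfrak g$, the first beginning with a basis of $\lambda_e$. Expand $a$ in the first and $b$ in the second, so that $\operatorname{tr}(ab)=\sum a_ib_i$. Set
$$u_e=(a_1,\dots,a_{r_e},\,b_{r_e+1},\dots,b_3).$$
These three functionals are independent on $\mathcal T_e$, and the other three components of $(a,b)$ vanish there.

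Say that the $a$-entries of $u_e$ *belong* to the plus end of $e$, and the $b$-entries to the minus end. By (6.1), the entries belonging to $v$ are independent on $\mathcal T_v$. If $\mathcal T_v^0$ is their common kernel, then
$$\bigoplus_v\mathcal T_v^0\xrightarrow{\ \cong\ }\bigoplus_eH^1(Y_e,T_e). \tag{6.2}$$

### 6.2 Representation schemes

Let $R_v$ be the scheme of homomorphisms $\pi_1V_v\to G$ that agree with $\rho$ on the $h_i$. Its tangent space at $\rho$ is $\mathcal T_v$. In its local ring at $\rho$, let $J_v$ be the ideal generated by the matrix entries of all $z_s-1$.

**Lemma 6.1.** $J_v^6=0$.

*Proof.* Work in the completion, where the entries of the matrices $Z_s=\log z_s$ generate $J_v$. Let $\bar w$ be the six-linear Lie monomial leading $w$. It is nonzero on $\mathfrak g$, since $\mathfrak g$ is perfect. The test relations give
$$\bar w(L_1Z_{s_1},\dots,L_6Z_{s_6})\equiv0\pmod{J_v^7}$$
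whenever each $L_j$ is one of the nine operators $\operatorname{Ad}\rho(h_i)$. By linearity this holds for all $L_j\in\operatorname{End}\mathfrak g$. Taking operators of rank one gives $J_v^6\subset J_v^7$. Apply Nakayama's lemma. ∎

Let $\alpha,\beta$ be the holonomies of the two circles of $T_e$. Let $R_e\subset\operatorname{Hom}(\pi_1Y_e,G)$ be the subscheme defined by the sixth power of the ideal of entries of $\alpha-1$ and $\beta-1$. Its tangent space at $\rho$ is $\mathcal T_e$. By Lemma 6.1, restriction gives maps of germs $R_v\to R_e$. The functions $a=-\log\alpha$ and $b=-\log\beta$ are regular on $R_e$, since the logarithm series terminate.

Near $\rho$, embed each $R_v$ and $R_e$ as a closed subscheme of a smooth affine variety $U_v$ or $U_e$ with the same tangent space. Let $\mathcal O_v,\mathcal O_e$ be the completed local rings of these varieties, and let $\mathfrak r_v,I_e$ be the defining ideals. They lie in the square of the maximal ideal, which we always denote by $\mathfrak m$.

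Lift $a,b$ to regular $\mathfrak g$-valued functions on $U_e$. Complete $u_e$ by regular functions $y_e$ to a coordinate system. The components of $(a,b)$ outside $u_e$ lie in $\mathfrak m^2$.

For each $e\ni v$, also lift the pullbacks of $a,b$ to regular functions on $U_v$, taking $b=0$ at a plus vertex and $a=0$ at a minus vertex. Complete the entries belonging to $v$ by regular functions $x_v$ to a coordinate system.

Define $j_{ve}:\mathcal O_e\to\mathcal O_v$ by sending $u_e$ to these lifts and $y_e$ to any regular lifts of its pullback. It induces the restriction map, so $j_{ve}(I_e)\subset\mathfrak r_v$. In our coordinates it is given by algebraic power series.

### 6.3 The Chern–Simons functional

Let $\mathcal O$ be a quotient of a formal power series ring over $\mathbb C$. An *$\mathcal O$-connection* on a connected submanifold $Z\subset M$ is an element
$$A\in\varprojlim_k\ \Omega^1(Z;\operatorname{ad}\rho)\otimes\mathfrak m/\mathfrak m^k .$$
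Its curvature is $F_A=dA+A\wedge A$. Gauge transformations are exponentials of the corresponding 0-forms. We use two standard facts.

- Every deformation of $\rho|_Z$ over $\mathcal O$ is the holonomy of a flat $\mathcal O$-connection. Two flat connections with the same based holonomy differ by a unique gauge transformation that is trivial at the base point [GM, §6].
- Forms and gauge transformations extend from a boundary face, and they lift from a quotient of $\mathcal O$. Compatible data of both kinds can be realized at once, by splitting the two surjections linearly.

A connection on $Y_e$ is *adapted* if its pullback to $T_e$ is $a\,d\theta+b\,d\psi$ with $a,b\in\mathfrak g\otimes\mathfrak m$. For such a connection put
$$CS(A)=\int_{Y_e}\operatorname{tr}\big(\tfrac12A\wedge dA+\tfrac13A\wedge A\wedge A\big),\qquad Q(A)=CS(A)+\tfrac12\sum_{i\le r_e}a_ib_i-\tfrac12\sum_{i>r_e}a_ib_i .$$
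Write $\delta$ for differentiation in the parameters. Stokes' theorem gives
$$\delta CS=\int\operatorname{tr}(F_A\wedge\delta A)+\tfrac12\operatorname{tr}(b\,\delta a-a\,\delta b).$$
Hence
$$\delta Q=\int_{Y_e}\operatorname{tr}(F_A\wedge\delta A)+\vartheta,\qquad\vartheta=\sum_{i\le r_e}b_i\,\delta a_i-\sum_{i>r_e}a_i\,\delta b_i . \tag{6.3}$$
Only the differentials of $u_e$ occur in $\vartheta$. There are two consequences.

(Q1) $Q$ is invariant under gauge transformations that are trivial on $T_e$.

(Q2) Suppose adapted connections $A,A'$ have the same $u_e$, and are equal and flat modulo an ideal $\mathfrak a$. Then $Q(A)\equiv Q(A')\pmod{\mathfrak a^2}$.

For (Q1), use the Bianchi identity in (6.3). For (Q2), integrate (6.3) along the segment from $A$ to $A'$; both the curvature and $A'-A$ vanish modulo $\mathfrak a$. All of this remains true for $\mathfrak{gl}_2$-valued connections with traceless boundary values.

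### 6.4 Edge potentials

Choose an adapted $\mathcal O_e$-connection $A_e$ with the boundary values $a,b$ of §6.2, which modulo $I_e$ is flat with the universal holonomy.

**Lemma 6.2.** *There is a regular germ $Q_e$ on $U_e$ with $Q_e\equiv Q(A_e)\pmod{I_e^2}$.*

*Proof.* Drop the index $e$, and shrink $U$ so that $R$ is connected. Let $\Lambda$ be the completion of $\mathbb C[U]$ along the ideal $I$ of $R$. It is regular with connected spectrum, so it is a domain. Therefore $\Lambda$ and its modules of forms $\Omega^i_\Lambda=\Omega^i_U\otimes\Lambda$ inject into their completions at $\rho$.

*First we construct the derivative over $\Lambda$.* The universal representation defines a finitely generated projective module over $C^\infty(Y)\otimes\mathbb C[R]$, with a flat connection along $Y$. On the boundary it has a trivialization, standard at the base point, in which the connection is $d+a\,d\theta+b\,d\psi$. The exponentials needed for this trivialization are finite sums, because $a$ and $b$ have nilpotent entries on $R$.

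Lift an idempotent to obtain a projective module $E$ over $\varprojlim_k C^\infty(Y)\otimes\mathbb C[U]/I^k$, and lift the boundary trivialization. Connections on $E$ exist and form an affine space. By lifting and then extending from the boundary, we obtain a connection $\nabla$ in both the $Y$ and $U$ directions such that:

- its $Y$-part is the given flat connection modulo $I$;
- on the boundary it is $d+\delta+a\,d\theta+b\,d\psi$.

Let $F$ be its curvature and $F_Y$ the component along $Y$. For a vector field $\partial$ on $U$, put
$$\eta(\partial)=\int_Y\operatorname{tr}\big(F_Y\wedge F(\partial,\cdot)\big).$$
Then $\eta\in I\,\Omega^1_\Lambda$.

Now pass to $\mathcal O$. Modulo $I$, the module $E$ with its connection along $Y$ is isomorphic to the constant bundle with connection $d+A$, compatibly with the boundary trivializations. Lift this isomorphism, keeping that compatibility. Then $\nabla=d+\delta+A'+C$. Here $A'$ is adapted, has the same boundary values as $A$, and equals $A$ modulo $I$. The $U$-component $C$ vanishes on the boundary.

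We have $F(\partial,\cdot)=\partial A'-d_{A'}C(\partial)$. The second term contributes nothing to $\eta$, by Bianchi and Stokes. So (6.3) gives $\delta Q(A')=\eta+\vartheta$. By the injectivity noted above, the form $\xi=\eta+\vartheta\in\Omega^1_\Lambda$ is closed. Its coefficients vanish on $R_{\rm red}$.

*Next we show that $\xi$ is exact over $\Lambda$.* We use Hartshorne's comparison theorem [Ha, Chapter IV, §1]. It says that the holomorphic de Rham complex of $U$, completed along $R$, resolves the constant sheaf on $R(\mathbb C)$, and that the resulting map $H^*(\Omega^\bullet_\Lambda)\to H^*(R(\mathbb C);\mathbb C)$ is an isomorphism.

A local primitive of $\xi$ in the analytic complex is locally constant on $R_{\rm red}$, since $\xi$ vanishes there. So there is a unique local primitive vanishing on $R_{\rm red}$. These primitives glue, and the class of $\xi$ is zero.

Thus $\xi$ has a primitive in $\Lambda$, which up to a constant is $Q(A')$. Take $Q_e\in\mathbb C[U]$ congruent to $Q(A')$ modulo $I^2$, and apply (Q2). ∎

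Since $I_e\subset\mathfrak m^2$, derivatives of elements of $I_e^2$ lie in $\mathfrak mI_e$. So (6.3) gives
$$Q_e\in\mathfrak m^3,\qquad\partial Q_e/\partial a_1\equiv b_1\pmod{I_e}\quad(e\in\mathcal E'), \tag{6.4}$$
$$\partial Q_e/\partial y_{e,i}\equiv\int_{Y_e}\operatorname{tr}(F_{A_e}\wedge\zeta_{e,i})\pmod{\mathfrak mI_e},\qquad\zeta_{e,i}=\frac{\partial A_e}{\partial y_{e,i}}(0). \tag{6.5}$$
The forms $\zeta_{e,i}$ are closed, pull back to zero on $T_e$, and represent a basis of $H^1(Y_e,T_e)$.

### 6.5 Vertex identities

**Lemma 6.3.** *For every vertex $v$:*

1. $\sum_{e\ni v}j_{ve}(Q_e)\in\mathfrak r_v^2$;
2. *the elements $j_{ve}(\partial Q_e/\partial y_{e,i})$, for $e\ni v$, generate $\mathfrak r_v$.*

*Proof.* Write $\mathfrak r=\mathfrak r_v$. Since $\pi_1K_v$ is free, the lifts chosen in §6.2 and the matrices $\rho(h_i)$ define a representation of it over $\mathcal O_v$. Realize it by a flat connection on $K_v$. Gauge this connection to have trivial transport along the arcs of $W_v$ and the form $a\,d\theta+b\,d\psi$ on each torus.

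By the two facts in §6.3, it extends to an $\mathcal O_v$-connection $A_v$ on $V_v$ which modulo $\mathfrak r$ is flat with the universal holonomy.

Modulo $\mathfrak r$, the connections $A_v|_{Y_e}$ and $j_{ve}A_e$ have the same based holonomy and the same boundary values. The based gauge transformation between them is therefore trivial on $T_e$. Lift it, keeping it trivial on $T_e$, and apply it to $j_{ve}A_e$. The two connections are now equal modulo $\mathfrak r$, and they have exactly the same $u_e$.

(1) One of $a,b$ is identically zero for $A_v$. So (Q1), (Q2) and Lemma 6.2 give
$$j_{ve}(Q_e)\equiv CS(A_v|_{Y_e})\pmod{\mathfrak r^2}.$$
The Chern–Simons integral over $K_v$ has zero derivative, because the curvature and the boundary terms vanish. It is therefore zero. Stokes' theorem now gives
$$\sum_{e\ni v}CS(A_v|_{Y_e})=\pm\tfrac12\int_{V_v}\operatorname{tr}(F_{A_v}\wedge F_{A_v})\in\mathfrak r^2 .$$

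(2) By Bianchi, $F_{A_v}$ is closed modulo $\mathfrak{mr}$, so it defines a class $o\in H^2(V_v)\otimes\mathfrak r/\mathfrak{mr}$. Modulo $\mathfrak{mr}$, the curvature of $j_{ve}A_e$ differs from $F_{A_v}|_{Y_e}$ by an exact form. By (6.5), the listed elements lie in $\mathfrak r$, and their classes in $\mathfrak r/\mathfrak{mr}$ are the pairings of $o|_{Y_e}$ with the $\zeta_{e,i}$.

Suppose they do not generate. By Nakayama's lemma they lie in an ideal $\mathfrak r'$ with $\mathfrak{mr}\subset\mathfrak r'\subset\mathfrak r$ and $\dim\mathfrak r/\mathfrak r'=1$. By duality, $o$ restricts to zero on every $Y_e$ modulo $\mathfrak r'$. By (6.1), $o$ itself vanishes modulo $\mathfrak r'$.

Subtracting a primitive from $A_v$ gives a flat connection over $\mathcal O_v/\mathfrak r'$. Its holonomy lifts the universal representation. The $h_i$ are part of a free basis of $\pi_1M$, so crossed homomorphisms can take arbitrary values on them. We can therefore correct the lift to agree with $\rho$ on the $h_i$.

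The universal property of $R_v$ now gives a ring section of $\mathcal O_v/\mathfrak r'\to\mathcal O_v/\mathfrak r$. Since $\mathfrak r\subset\mathfrak m^2$, this section is surjective on cotangent spaces, and hence surjective. This forces $\mathfrak r'=\mathfrak r$, a contradiction. ∎

### 6.6 Conclusion

We apply Proposition 5.1 with
$$P_e=Q_e(0,y_e),\qquad q_e=\frac{\partial Q_e}{\partial a_1}(0,y_e),\qquad x^\pm=(x_v)_{v\in\mathcal V_\pm}.$$
The required orders of vanishing follow from (6.4).

On the plus side, set the coordinate $a_1$ of each $e\in\mathcal E'$ equal to $t_e$, and set all other entries of all $u_e$ equal to zero. On the minus side, set all $u_e$ equal to zero. Let $y_e^\pm$ be the resulting specialization of $j_{ve}(y_e)$, where $v$ is the $\pm$ end of $e$. Then $\sum Q_e$ specializes to $\Phi_\pm$.

Hypothesis (1) is (6.2). By Lemma 6.3, $\mathfrak j_\pm$ is generated by the images of the $\mathfrak r_v$ with $v\in\mathcal V_\pm$, and hypothesis (2) holds. Here we use that ideal memberships descend from formal to algebraic power series, by faithful flatness.

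Modulo $\mathfrak r_v$, the function $a_1$ lies in $J_v$ at a plus vertex. By (6.4), so does $j_{ve}(\partial Q_e/\partial a_1)$ at a minus vertex. Any set of more than $5|\mathcal V_\pm|$ edges contains six with a common end in $\mathcal V_\pm$. Lemma 6.1 therefore gives hypothesis (3) with $N_\pm=5|\mathcal V_\pm|$. We conclude that
$$\tfrac12|\mathcal E|\le|\mathcal E'|\le5|\mathcal V| .$$
This proves Theorem 4.1 and completes the proof of Theorem 1.1. ∎

## References

- [Ad] S. I. Adian, *Random walks on free periodic groups*, Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982).
- [BKKPR] S. Behrens, B. Kalmár, M. H. Kim, M. Powell, A. Ray (eds.), *The Disc Embedding Theorem*, Oxford University Press, 2021.
- [BV] L. Bartholdi, B. Virág, *Amenability via random walks*, Duke Math. J. 130 (2005).
- [F1] M. Freedman, *The topology of four-dimensional manifolds*, J. Differential Geom. 17 (1982).
- [F2] M. Freedman, *The disk theorem for four-dimensional manifolds*, Proc. ICM Warsaw, 1983.
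- [FQ] M. Freedman, F. Quinn, *Topology of 4-Manifolds*, Princeton University Press, 1990.
- [FT] M. Freedman, P. Teichner, *4-manifold topology I: Subexponential groups*, Invent. Math. 122 (1995).
- [GM] W. Goldman, J. Millson, *The deformation theory of representations of fundamental groups of compact Kähler manifolds*, Publ. Math. IHÉS 67 (1988).
- [Gr] M. Gromov, *Random walk in random groups*, Geom. Funct. Anal. 13 (2003).
- [Ha] R. Hartshorne, *On the de Rham cohomology of algebraic varieties*, Publ. Math. IHÉS 45 (1975).
- [HR] F. Hegenbarth, D. Repovš, *Applications of controlled surgery in dimension 4: Examples*, arXiv, 2006.
- [K1] V. Krushkal, *Exponential separation in 4-manifolds*, Geom. Topol. 4 (2000).
- [K2] V. Krushkal, *4-manifold topology and collision rank of groups*, arXiv:2609.25198.
- [Ke] H. Kesten, *Full Banach mean values on countable groups*, Math. Scand. 7 (1959).
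- [KL] V. Krushkal, R. Lee, *Surgery on closed 4-manifolds with free fundamental group*, Math. Proc. Cambridge Philos. Soc. 133 (2002).
- [KQ] V. Krushkal, F. Quinn, *Subexponential groups in 4-manifold topology*, Geom. Topol. 4 (2000).
- [LM] Y. Lodha, J. T. Moore, *A nonamenable finitely presented group of piecewise projective homeomorphisms*, Groups Geom. Dyn. 10 (2016).
- [O1] OpenAI, *A boundary-only obstruction to four-dimensional disk embedding*, preprint, 24 September 2026, github.com/openai/math.
- [O2] OpenAI, *A marked tensor obstruction to four-dimensional disk embedding*, preprint, 24 September 2026, github.com/openai/math.
- [PRT] M. Powell, A. Ray, P. Teichner, *The 4-dimensional disc embedding theorem and dual spheres*, Selecta Math. (2025).
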